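\documentclass{amsart}
\usepackage{geometry,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\FPdim}{\operatorname{FPdim}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\mathsf{ad}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Vecc}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\bk}{\Bbbk}
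\newcommand{\mF}{\mathbb{F}}
\newcommand{\mK}{\mathbb{K}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\odd}{\bar{\mathbf{1}}}

\title[Higher Frobenius functors detect fibering]{Higher Frobenius functors detect fibering over the higher Verlinde categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Coulembier and Flake that higher Frobenius functors detect which symmetric tensor categories of moderate growth fibre over $\Ver_{p^n}$. This was known for $n=1$ and for finite tensor categories. For each of their functors we determine the Verlinde category that it detects. We deduce an elementary criterion: a tensor category of moderate growth fibres over $\Ver_{p^n}$ if and only if no subobject $\unit\subset X$ has its $p^n$-th tensor power in the image of the symmetriser. We also obtain a version for tensor categories of arbitrary growth with projective objects.
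\end{abstract}

\maketitle

\section{Introduction}

Deligne proved in \cite{De} that a (symmetric) tensor category over an algebraically closed field of characteristic zero admits a tensor functor to (`fibres over') the category $\sVec$ of supervector spaces if and only if it is of moderate growth. Representation categories of affine supergroup schemes are thereby recognised by an intrinsic property.

From now on the ground field $\bk$ is algebraically closed of characteristic $p>0$. Then $\sVec$ lies at the bottom of the tower of higher Verlinde categories
$$\Ver_p\;\subset\;\Ver_{p^2}\;\subset\;\Ver_{p^3}\;\subset\;\cdots$$
from \cite{BE1,BEO,Co}, and Deligne's theorem splits into two problems. The first is \cite[Conjecture~1.4]{BEO}, that every tensor category of moderate growth fibres over the union of the tower. The second is to recognise intrinsically the categories that fibre over a given $\Ver_{p^n}$. For $n=1$ the answer is exactness of the Frobenius functor $\Fr:\cC\to\cC\boxtimes\Ver_p$. This was proved for fusion categories in \cite{Os}, for finite tensor categories in \cite{EO}, and for all tensor categories of moderate growth in \cite{CEO}.

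In this paper we solve the second problem for all $p$ and $n$. We neither assume nor prove the conjecture in the first.

\subsection{Detection of fibering}
Let $E\subset\bk$ be an additive subgroup of order $p^n>1$. Coulembier and Flake \cite{CF1} attach to it a functor $\Theta^E:\Rep E\to\Ver_{p^n}$, and from it the higher Frobenius functors
$$\Phi^E_{\cC}:\;\cC\to\cC\boxtimes\Ver_{p^n},\qquad X\mapsto\Theta^E(X^{\otimes E}).$$
They index these by the faithful two-dimensional representation of $C_p^n$ coming from $E\subset\bk\subset SL_2(\bk)$. The case $E=\mF_p$ gives $\Fr$. Their main conjecture, see \cite[\S1.2]{CF1}, has two parts. It asserts that the functors are symmetric monoidal, and that for suitable $E$ a tensor category $\cC$ of moderate growth fibres over $\Ver_{p^n}$ exactly when $\Phi^E_{\cC}$ is exact.

The first part has since been proved in \cite{CF2}, and by other methods in \cite{OA,Sh}. The papers \cite{CF2,OA} go on to prove \cite[Conjecture~1.4]{BEO} for finite tensor categories, and \cite{CF2} shows that higher Frobenius functors detect fibering for such categories. Without finiteness, the second part has to our knowledge remained open for every $n>1$, even for $\Ver_4$, see \cite[Conjecture~7.3.1]{CF1}.

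Write
$$\prod_{e\in E}(t-e)\;=\;b_0t+b_1t^p+\cdots+b_nt^{p^n},$$
and define the {\bf height} $h(E)$ as the least $i\ge1$ with $b_i\neq0$. A general $E$ has height $1$, and $h(E)=n$ if and only if $E$ is a scalar multiple of $\mF_{p^n}$. We prove in Section~\ref{SecProofs}:

\begin{atheorem}\label{ThmA}
For a tensor category $\cC$ of moderate growth, $\Phi^E_{\cC}$ is exact if and only if $\cC$ fibres over $\Ver_{p^{h(E)}}$. In particular, $\Phi^E$ detects fibering over $\Ver_{p^n}$ precisely when $E$ is a scalar multiple of $\mF_{p^n}$.
\end{atheorem}

\subsection{A criterion in terms of symmetric groups}
Since Theorem~\ref{ThmA} covers every $E$, the functors can be eliminated from the criterion. What remains involves only the braid action of the symmetric group. We prove in Section~\ref{SecSym}:

\begin{atheorem}\label{ThmB}
Let $q=p^n>1$. The following are equivalent for a tensor category $\cC$ of moderate growth:
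\begin{enumerate}
\item $\cC$ fibres over $\Ver_q$;
\item there is no monomorphism $\alpha:\unit\to X$ for which $\alpha^{\otimes q}$ factors through the image of the endomorphism $\sum_{w\in\fS_q}w$ of $X^{\otimes q}$;
\item for the injective hull $I$ of $\unit$ in $\operatorname{Ind}\cC$, the $\fS_q$-module $\Hom(I^{\otimes q},I)$ is not projective.
\end{enumerate}
\end{atheorem}

\subsection{Beyond moderate growth}
When there are projective objects, our argument needs no growth condition. The Frobenius exact categories then take the place of $\Ver_p$, see Section~\ref{SecProofs}:

\begin{atheorem}\label{ThmC}
Let $\cC$ be a tensor category of arbitrary growth with a non-zero projective object, and let $E=\mF_{p^n}$. Then $\Phi^E_{\cC}$ is exact if and only if $\cC$ fibres over $\cS\boxtimes\Ver_{p^n}$ for some Frobenius exact tensor category $\cS$.
\end{atheorem}

\subsection{Method}
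In a finite tensor category, exactness can be tested on one projective object, and Frobenius--Perron dimensions are available. In general we have neither tool.

Following \cite[\S4.3]{CF1}, we reduce to showing that $\cC$ is Frobenius exact when $\Phi^E_{\cC}$ is exact with values in $\cC\boxtimes\sVec$. The difficulty is that $\Theta^E$ only sees an infinitesimal neighbourhood of one point of the support variety of $X^{\otimes E}$, while $\Fr$ sees a different point. The main new ingredient is a rigidity result which carries information away from the first point. We show that the successive obstructions to doing so are derivations of $\Theta^E$. An exact Frobenius functor annihilates derivations, much as the Frobenius morphism of a scheme does.

We conclude with a count that combines the alternating dimension, and its stabilisation under iterated Frobenius functors, from \cite{CEO} with a subadditivity argument as in \cite{EO}. The height is found by taking Evens norms of exact sequences in $\Ver_{p^m}$ modelled on those in \cite{BE2}; for $p^n=4$ this recovers a computation from \cite[\S7.2]{CF1}. The reduction to elementary abelian subgroups in the proof of Theorem~\ref{ThmB} has a finite-dimensional counterpart in \cite{CF2}.

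\subsection*{Structure of the paper}
Section~\ref{SecPrel} collects background. Section~\ref{SecDer} constructs the derivations and concerns only representations of $E$. In Section~\ref{SecFib} we prove that exactness of $\Phi^E_{\cC}$ implies fibering over $\Ver_{p^n}$. In Section~\ref{SecHeight} we bring in the height and prove Theorems~\ref{ThmA} and~\ref{ThmC}. Section~\ref{SecSym} contains the proof of Theorem~\ref{ThmB}.

\section{Preliminaries}\label{SecPrel}

We follow the terminology of \cite[\S2]{CF1}. We write $\ell(X)$ for the length of $X$, $X^{ss}$ for the direct sum of its simple constituents, and $\odd$ for the odd line. For $p=2$ we set $\sVec=\Vecc$ and $\odd=\unit$.

\subsection{Tensor categories and functors}

\subsubsection{}\label{Exact}
`LSM' stands for $\bk$-linear symmetric monoidal. We call a functor {\bf twisted} if it is linear up to some (possibly trivial) power of the Frobenius automorphism of $\bk$. By \cite[\S2.2]{CF1}, a twisted LSM functor between tensor categories is exact if and only if it is faithful. By adjunction, this means that it annihilates no monomorphism $\unit\to X$. If the source has a projective object $P\neq0$, it also means that $P$ is not annihilated.

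\subsubsection{}
Let $L$ be a simple object of a tensor category $\cC$, with injective hull $I_L$ in $\operatorname{Ind}\cC$. The functor $\omega_L=\Hom(-,I_L)^\ast$ is exact, and $\dim\omega_L(X)=[X:L]$. The functor $\omega=\bigoplus_L\omega_L$ is exact and faithful. For a finite group $G$, we view $\cC\boxtimes\Rep G$ as the category of $G$-representations in $\cC$, so that $\omega_L$ sends it to $\Rep G$.

\begin{lemma}\label{LemOmega}
Let $N,N'\in\cC\boxtimes\Rep G$.
\begin{enumerate}
\item Naturally in $N$ and $N'$, the module $\omega(N\otimes N')$ is a direct sum of modules $\omega_L(N)\otimes\omega_{L'}(N')$, in which every pair $(L,L')$ occurs.
\item For a twisted tensor functor $F$ on $\cC$, the module $\omega(FN)$ is a direct sum of Frobenius twists of modules $\omega_L(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dual of an exact linear functor $\omega':\cC\to\Vecc$ is represented by an injective ind-object. Hence $\omega'\simeq\bigoplus_L\omega_L\otimes\omega'(L)$. Apply this to $\omega\circ\otimes$ on $\cC\boxtimes\cC$, and to $\omega\circ F$ with its scalars untwisted.
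\end{proof}

\subsubsection{}\label{Extend}
Let $T$ be a linear functor from a full additive subcategory $\cD\subset\Rep G$, closed under summands, to a tensor category $\cV$. Realising $\cC$ as a category of comodules, as in \cite[\S3]{CF1}, one obtains $T(N)\in\cC\boxtimes\cV$ for each $N\in\cC\boxtimes\Rep G$ with $\omega(N)\in\cD$. This construction also applies to natural transformations. It commutes with exact linear functors in the variable $\cC$, in particular with $\omega_L$ and with $\otimes:\cC\boxtimes\cC\to\cC$. It is therefore compatible with monoidal structures.

\subsection{Higher Verlinde categories}\label{SecVer}
Let $T_i$ and $\nabla_i$ be the indecomposable tilting module and the induced module of $SL_2$ of highest weight $i$. Set $V=T_1$ and $St_m=T_{p^m-1}=\nabla_{p^m-1}$. The finite tensor category $\Ver_{p^m}$ receives an LSM functor $T\mapsto T^{[m]}$ from tilting modules, which annihilates $St_m$. We use the following facts from \cite[\S4]{BEO} and \cite[\S2.3]{CF1}.
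\begin{enumerate}
\item[(V1)] The simple objects of $\Ver_{p^m}$ are the pairwise non-isomorphic objects $\bigotimes_{j=1}^mT_{i_j}^{[j]}$, for $0\le i_j<p$ and $i_1<p-1$. The invertible ones are $\unit$ and $\odd=T_{p-2}^{[1]}$. The simple object $St_{m-1}^{[m]}\simeq\bigotimes_{j=2}^mT^{[j]}_{p-1}$ is projective.
\item[(V2)] $\Ver_{p^m}$ is incompressible. Its tensor subcategories are $\Vecc$, $\sVec$, and $\Ver^+_{p^j}\subset\Ver_{p^j}$ for $j\le m$. The category $\Ver_{p^j}^+$ contains non-zero projective objects of $\Ver_{p^j}$.
\item[(V3)] $\Ver_{p^m}$ has a Frobenius-linear tensor auto-equivalence, which fixes the simple objects and the tensor subcategories.
\end{enumerate}

\begin{theorem}[{\cite[Theorem~1.1]{CEO}}]\label{ThmCEO}
A tensor category fibres over $\Ver_p$ if and only if it is of moderate growth and $\Fr$ is exact on it.
\end{theorem}

\subsection{Higher Frobenius functors}
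Fix an additive subgroup $E\subset\bk$ of order $q=p^n>1$, with $\mF_p$-basis $\lambda_1,\dots,\lambda_n$. We write $g_e\in\bk E$ for the element corresponding to $e\in E$, and $\fm\subset\bk E$ for the augmentation ideal. We restrict $SL_2$-modules to $E$ through a root subgroup. Then $\nabla_i$ becomes the space of polynomials of degree at most $i$, with $E$ acting by translations.

Let $\iota:\unit\to V$ be the inclusion of the constants, and let $S$ be the restriction of $St_{n-1}$. Let $\cI\subset\Rep E$ consist of the direct sums of restrictions of the $T_i$ with $i\ge p^{n-1}-1$. For $a\in\mZ$, write $\Sigma^a$ for the Heller shift $\Omega^{-a}\unit$, and set $\Sigma=\Sigma^1$.

The following theorem is \cite[\S5.4]{CF1}, combined with the proof of \cite[Conjecture~5.4.2(1)]{CF1} in \cite{CF2,Sh}.

\begin{theorem}\label{ThmTheta}
The subcategory $\cI$ is closed under tensoring with arbitrary $E$-modules. There is an LSM functor $\Theta=\Theta^E:\Rep E\to\Ver_q$ with the following properties.
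\begin{enumerate}
\item It sends the restriction of a tilting module $T$ to $T^{[n]}$, and every projective object of $\Ver_q$ is the image of a module in $\cI$. It annihilates all modules induced from proper subgroups.
\item For $Q\in\cI$ and $M\in\Rep E$, the map $\Hom_E(Q,M)\to\Hom(\Theta Q,\Theta M)$ is surjective. Its kernel consists of the morphisms that factor through $Q\otimes\iota:Q\to Q\otimes V$.
\end{enumerate}
\end{theorem}

In particular $\Theta$ factors through the stable category. The object $\Theta(\Sigma)$ is invertible of dimension $-1$, so it is $\odd$.

\begin{lemma}\label{LemBasic}
\begin{enumerate}
\item We have $S\simeq\bk E/(u)$ for some $u\in\fm\setminus\fm^2$. Writing $u\equiv\sum_i\mu_i(g_{\lambda_i}-1)$ modulo $\fm^2$, we have
$$\textstyle\sum_i\mu_i\lambda_i^{p^j}=\delta_{j,n-1}\qquad\text{for }0\le j<n.$$
\item The morphism $\iota^{\otimes(q-1)}$ is stably zero. So is every composite of $q-1$ morphisms in $\cI$ that are annihilated by $\Theta$. Modules in $\cI$ with isomorphic images under $\Theta$ are stably isomorphic.
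\item $\Theta(M)=0$ if and only if $S\otimes M$ is projective, if and only if $M$ is free over $\bk[u]\simeq\bk[t]/t^p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluation identifies $\nabla_{q-1}$ with the regular module of functions on $E$. Choose $u=\sum_eu_eg_e$ with $\sum_eu_ee^j=\delta_{j,p^{n-1}}$ for $0\le j<q$. By Taylor's formula, $u$ acts on $\nabla_{q-1}$ as the $p^{n-1}$-th divided derivative, whose kernel is $S$. Additive polynomials pair trivially with $\fm^2$. This gives the equations for $\mu$ and shows that $u\notin\fm^2$. So $\bk E$ is free over $\bk[u]$, and $S\simeq u^{p-1}\bk E\simeq\bk E/(u)$.

The image of $\iota^{\otimes(q-1)}$ is an extremal weight space of $V^{\otimes(q-1)}$, so it lies in a summand $St_n\simeq\bk E$. The rest of part (2) follows from Theorem~\ref{ThmTheta}(2).

The first equivalence in (3) follows from (2) and $\Theta(S)\neq0$. For the second, $S$ is self-dual, so $\widehat H^\ast(E,S\otimes M)$ is the Tate cohomology of $M$ over $\bk[u]$.
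\end{proof}

\begin{lemma}\label{LemGamma}
Let $\Gamma:\Rep SL_2\to\Ver_{p^m}$ be restriction to $\mF_{p^m}$ followed by $\Theta^{\mF_{p^m}}$. Then $\Gamma$ preserves short exact sequences of modules with weights less than $p^m$. Moreover,
$$\Gamma(\nabla_{p^m-2})\simeq\odd\qquad\text{and}\qquad\Gamma(\nabla_{p^m-p})\simeq\odd\otimes\Gamma(\nabla_{p-2}).$$
\end{lemma}
\begin{proof}
Such modules become tilting when tensored with $St_{m-1}$, see \cite[Lemma~3.3]{BEO}, and the sequence then splits. As tensoring with $\Gamma(St_{m-1})$ is exact and faithful, the first claim follows.

Consider the form $\sum_{e\in\mF_{p^m}}f(e)f'(e)$ on the regular module $\nabla_{p^m-1}$. The orthogonal complement of $\nabla_c$ is $\nabla_{p^m-2-c}$, so the latter is stably isomorphic to $\Sigma^{-1}\otimes\nabla_c^\ast$. Take $c=0$ and $c=p-2$.
\end{proof}

\subsubsection{}
Let $X^{\otimes E}$ be the $q$-th tensor power of $X$, with its factors permuted regularly by $E$. Then $\Phi^E_{\cC}(X)=\Theta^E(X^{\otimes E})$ defines a twisted LSM functor, see \cite[\S5.2]{CF1}. We abbreviate it to $\Phi$, and call $\cC$ {\bf $\Phi$-exact} if it is exact. If $F$ is a tensor functor twisted by $\sigma$, then transport of structure gives
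\begin{equation}\label{EqNat}
(F\boxtimes\sigma)\circ\Phi^E\;\simeq\;\Phi^{\sigma E}\circ F,
\end{equation}
where $\sigma$ also denotes the auto-equivalence of $\Ver_q$ from (V3). In particular, a category that fibres over a $\Phi$-exact category is $\Phi$-exact.

For $E=\mF_p$, the functor $\Theta$ is semisimplification. So for a monomorphism $\alpha:\unit\to X$, we have $\Fr(\alpha)\neq0$ if and only if $\omega_{\unit}(\alpha^{\otimes p})$ is a split monomorphism of $C_p$-modules.

\section{Derivations of \texorpdfstring{$\Theta$}{Theta}}\label{SecDer}

\subsection{Statement}
Let $\cD\subset\Rep E$ be the full subcategory of modules $M$ with $\Theta(M)\in\sVec$. We call a full subcategory of $\cD$ {\bf admissible} if it contains $\unit$ and all modules annihilated by $\Theta$, and is closed under direct sums, summands and tensor products. A {\bf derivation} on it consists of an object $W\in\sVec$ and a natural transformation $\delta_M:\Theta M\to W\otimes\Theta M$ with
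$$\delta_{M\otimes N}\;=\;\delta_M\otimes1+1\otimes\delta_N,$$
where $W$ is moved to the left by the braiding.

Every $z\in\fm$ satisfies $z^p=0$. Let $\beta(M,z)$ be the number of Jordan blocks of $z$ on $M$ of size less than $p$.

\begin{theorem}\label{ThmDer}
For each $v\in\fm$, there is a chain $\cD=\cD_0\supset\cD_1\supset\cdots$ of admissible subcategories with the following properties.
\begin{enumerate}
\item For each $j$ there is a derivation $\delta$ on $\cD_j$ with $\cD_{j+1}=\{M\in\cD_j\mid\delta_M=0\}$.
\item If $M\in\cD_j$ and $j\ge pq\dim M$, then $\beta(M,v)\ge\ell(\Theta M)$.
\end{enumerate}
\end{theorem}

The rest of the section is the proof. We fix $v$ and deform $S$ along the line $u_s=u+sv$.

\subsection{A Bockstein operator}

\subsubsection{}\label{Deform}
For $r\ge0$ set
$$A_r=\bk[s]/s^{r+1},\qquad S_r=A_rE/(u_s),\qquad\cE_r=\End_{A_r}(S_r).$$
Complete $u$ to a basis of $\fm/\fm^2$ by elements $x_1,\dots,x_{n-1}\in\fm$. Then $A_rE$ is the truncated polynomial algebra over $A_r$ in $u_s,x_1,\dots,x_{n-1}$. Hence $S_r$ has a filtration by $p^{n-1}$ trivial modules $A_r$. It also has an $A_r$-split complete resolution by copies of $A_rE$, with differentials $u_s$ and $u_s^{p-1}$. So for an $A_rE$-module $N$,
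\begin{equation}\label{EqTate}
\widehat H^a(E,\Hom_{A_r}(S_r,N))\;=\;\begin{cases}\ker u_s/\im u_s^{p-1}&\text{for $a$ even,}\\ \ker u_s^{p-1}/\im u_s&\text{for $a$ odd,}\end{cases}
\end{equation}
with kernels and images taken in $N$.

For $M\in\Rep E$, set $H_r(M)=\widehat H^0(E,\cE_r\otimes M)$. We identify $\widehat H^a(E,\cE_r\otimes M)$ with $H_r(M\otimes\Sigma^a)$. The algebra structure of $\cE_r$ gives cup products $H_r(M)\otimes H_r(N)\to H_r(M\otimes N)$. The space $H(M):=H_0(M)$ consists of the stable morphisms $S\to S\otimes M$, and there the product is $\phi\psi=(\phi\otimes N)\circ\psi$.

\subsubsection{}
Let $M\in\cD$ and $m=\ell(\Theta M)$. By Lemma~\ref{LemBasic}(2), there is a stable isomorphism $\bigoplus_{k=1}^mS\otimes\Sigma^{a_k}\to S\otimes M$ for suitable $a_k$. Its components are elements $\phi_k\in H(M\otimes\Sigma^{-a_k})$, and for every $N$ we get a bijection
\begin{equation}\label{EqFree}
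\bigoplus_{k=1}^mH(\Sigma^{a_k}\otimes N)\;\xrightarrow{\sim}\;H(M\otimes N),\qquad(\psi_k)\mapsto\sum_k\phi_k\psi_k.
\end{equation}
By \eqref{EqTate} we have $H_r(\Sigma^a)=S_r$. In particular $\dim H(M)=p^{n-1}m$.

\subsubsection{}
We call $M\in\cD$ {\bf $r$-flat} if $H_r(M\otimes\Sigma^a)\to H(M\otimes\Sigma^a)$ is surjective for all $a$. The modules $\Sigma^a$ are $r$-flat for all $r$. By \eqref{EqFree}, tensor products of $r$-flat modules are $r$-flat.

If $M$ is $r$-flat, then it is $r'$-flat for all $r'\le r$, and multiplication by $s$ gives short exact sequences
\begin{equation}\label{EqFlat}
0\to H_{r'-1}(M)\xrightarrow{s}H_{r'}(M)\to H(M)\to0,\qquad1\le r'\le r.
\end{equation}
So $\dim H_r(M)=(r+1)\dim H(M)$. Moreover, for $r'\le r$, any lift of a basis of $H(M)$ generates $H_{r'}(M)$ over $\bk[s]$.

\subsubsection{}
Let $r\ge1$ and let $M$ be $(r-1)$-flat. The square-zero extension of $E$-algebras
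$$0\to\cE_0\xrightarrow{s^r}\cE_r\to\cE_{r-1}\to0$$
has a connecting map $H_{r-1}(M)\to H(M\otimes\Sigma)$. It vanishes on $sH_{r-1}(M)$, since multiplication by $s$ on $\cE_{r-1}$ lifts to a map $\cE_{r-1}\to\cE_r$. By the preceding paragraph, $H_{r-1}(M)/sH_{r-1}(M)=H(M)$. We obtain a map
$$\partial:\;H(M)\to H(M\otimes\Sigma),$$
which is natural in $(r-1)$-flat modules. As it is the connecting map of a square-zero extension, it satisfies
$$\partial(\phi\psi)=(\partial\phi)\psi+\phi(\partial\psi).$$
The module $M$ is $r$-flat if and only if $\partial$ vanishes on every $H(M\otimes\Sigma^a)$.

\subsection{Leading terms}
The operator $\partial$ is not yet a derivation of $\Theta$. To obtain one, we filter $H(M)$. Let $H^{(i)}(M)$ consist of the classes of the morphisms
$$\psi\circ(S\otimes\iota^{\otimes i}),\qquad\psi\in\Hom_E(S\otimes V^{\otimes i},S\otimes M).$$
This is a decreasing filtration with $H^{(0)}=H$ and $H^{(q-1)}=0$, and $H^{(i)}(M)H^{(j)}(N)\subset H^{(i+j)}(M\otimes N)$. By Theorem~\ref{ThmTheta}(2), $H^{(1)}(M)$ is the kernel of $\Theta$ on $H(M)$. Set $G^i=H^{(i)}/H^{(i+1)}$.

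\begin{lemma}\label{LemGr}
There are objects $W_i\in\sVec$, with $W_0=\unit$, and natural isomorphisms
$$G^i(M)\;\simeq\;\Hom(\unit,W_i\otimes\Theta M),\qquad M\in\cD.$$
Under these, the products from $G^i(M)\otimes G^0(N)$ and from $G^0(M)\otimes G^i(N)$ to $G^i(M\otimes N)$ become the tensor product of morphisms.
\end{lemma}
\begin{proof}
Set $Y_i=\Theta(S\otimes V^{\otimes i})^\ast\otimes\Theta S$. By Theorem~\ref{ThmTheta}(2), the rule $\Theta(\psi)\mapsto\psi\circ(S\otimes\iota^{\otimes i})$ is a well-defined surjection
$$\Hom(\unit,Y_i\otimes\Theta M)\to G^i(M).$$
Since $\Theta M\in\sVec$, we may replace $Y_i$ by its largest subobject $Y_i'$ in $\sVec$.

For $M,M'\in\cD$ and any $f:\Theta M\to\Theta M'$, the morphism $\Theta S\otimes f$ lifts to a morphism $S\otimes M\to S\otimes M'$. So the kernel of the surjection is functorial in the supervector space $\Theta M$. It is therefore of the form $\Hom(\unit,R_i\otimes\Theta M)$ for a subobject $R_i\subset Y_i'$. Set $W_i=Y_i'/R_i$.

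By (V1), $\Theta S$ is simple, and it is not isomorphic to $\odd\otimes\Theta S$ if $p>2$. So $Y_0'=\unit$, while $R_0=0$. Thus $\phi\in G^0(M)$ corresponds to the morphism $x:\unit\to\Theta M$ with $\Theta(\phi)=\Theta S\otimes x$. To compute either product, move $\iota^{\otimes i}$ to the start of the composite by the interchange law, and apply $\Theta$ to what remains. The result is $\Theta(\psi)$ tensored with $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmDer}}

\subsubsection{The chain}
For $r\ge1$ and $0\le i\le q-1$, let $\cD(r,i)$ consist of the $(r-1)$-flat modules $M$ with
$$\partial H(M\otimes\Sigma^a)\;\subset\;H^{(i)}(M\otimes\Sigma^{a+1})\qquad\text{for all }a.$$
This category is closed under tensor products by \eqref{EqFree} and the Leibniz rule, so it is admissible. We have $\cD(1,0)=\cD$. Both $\cD(r,q-1)$ and $\cD(r+1,0)$ consist of the $r$-flat modules. We may therefore set $\cD_j=\cD(r,i)$ for $j=(r-1)(q-1)+i$.

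\subsubsection{The derivations}
Let $i<q-1$ and $M\in\cD(r,i)$. By \eqref{EqFree}, each $\phi\in H^{(1)}(M)$ equals $\sum_k\phi_k\psi_k$ with $\psi_k\in H^{(1)}(\Sigma^{a_k})$. As $\partial\psi_k=0$, we find that $\partial\phi=\sum_k(\partial\phi_k)\psi_k$ lies in $H^{(i+1)}(M\otimes\Sigma)$. So $\partial$ induces a map $G^0(M)\to G^i(M\otimes\Sigma)$. With $W=W_i\otimes\Theta\Sigma$, Lemma~\ref{LemGr} turns this into a natural map
$$\delta'_M:\;\Hom(\unit,\Theta M)\to\Hom(\unit,W\otimes\Theta M).$$
It satisfies the Leibniz rule for tensor products of morphisms, and it vanishes for $M=\Sigma^a$.

There is a unique morphism $\delta_M:\Theta M\to W\otimes\Theta M$ such that
$$(\delta_M\otimes1)\circ x\;=\;\delta'_{M\otimes\Sigma^a}(x)\qquad\text{for all $a$ and all }x:\unit\to\Theta M\otimes\Theta\Sigma^a.$$
Indeed, the cases $a=0,1$ (only $a=0$ if $p=2$) define $\delta_M$ on the even and odd parts. The other cases follow by tensoring $x$ with an isomorphism $\unit\to\Theta\Sigma^b$, which $\delta'$ annihilates. The morphisms $x$ span $\Theta M$, so $\delta$ inherits naturality and the Leibniz rule. By construction, $\delta_M=0$ if and only if $M\in\cD(r,i+1)$. This proves part (1).

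\subsubsection{The inequality}
Let $M$ be as in part (2). Then $M$ is $r$-flat for $r=p\dim M$. Set $m=\ell(\Theta M)$. By \eqref{EqFlat}, we have $\dim H_r(M)=(r+1)p^{n-1}m$. On the other hand, $\cE_r\otimes M=\Hom_{A_r}(S_r,S_r\otimes M)$. The filtration of $S_r$ from \ref{Deform} and equation \eqref{EqTate} thus give
$$(r+1)m\;\le\;\dim(\ker u_s/\im u_s^{p-1}),$$
where $u_s$ acts on $A_r\otimes M$.

Let $\rho_k$ be the rank of $u_s^k$ on $\bk(s)\otimes M$, so that $\rho_k\ge\rk(v^k)$. A non-zero minor of $u_s^k$ of size $\rho_k$ has degree at most $k\dim M$ in $s$. By the Smith normal form over $\bk[[s]]$, the image of $u_s^k$ on $A_r\otimes M$ has dimension at least $(r+1)\rho_k-k\dim M$. Taking $k=1$ and $k=p-1$, we find
$$(r+1)m\;\le\;(r+1)\bigl(\dim M-\rk v-\rk v^{p-1}\bigr)+p\dim M\;=\;(r+1)\beta(M,v)+r.$$
Hence $m\le\beta(M,v)$. \qed

\section{Exactness implies fibering}\label{SecFib}

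In this section $E$ is arbitrary of order $q=p^n$. We set $\cV=\Ver_q$ and let $\sigma$ be the $q$-th power map of $\bk$, by which $\Phi$ is twisted. We say that a tensor category $\cC$ is of {\bf super type} if it is $\Phi$-exact and $\Phi_{\cC}$ takes values in $\cC\boxtimes\sVec$.

\subsection{Reduction to super type}

\begin{lemma}\label{LemSimple}
For every simple object $L\in\cV$, we have $\Phi(L)\in\sVec\boxtimes\cV$.
\end{lemma}
\begin{proof}
By (V1), it suffices to treat $Z=\Phi(V^{[m]})\in\Ver_{p^m}\boxtimes\cV$ for $m\le n$. Let $U_j$ be the Chebyshev polynomial that expresses the character of $\nabla_j$ in that of $V$. As $St_m^{[m]}=0$, the number $\FPdim(Z)$ is a root of $U_{p^m-1}$, so it is less than $2$. Non-invertible simple objects have Frobenius--Perron dimension at least $\sqrt2$. So either $Z=0$, or $Z=L'\boxtimes L''$ is simple with one invertible factor.

Assume that $L'$ is not invertible. Then $\Theta\,\omega_{L'}((V^{[m]})^{\otimes E})=L''$ has categorical dimension $\pm1$. As $\Theta$ preserves dimensions, the multiplicity of $L'$ in $(V^{[m]})^{\otimes q}$ is prime to $p$. However, for $x=[V^{[m]}]$ in the Grothendieck ring modulo $p$, Lemma~\ref{LemGamma} gives
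$$x^{p^m}\;=\;U_{p^m}(x)-U_{p^m-2}(x)\;=\;xU_{p^m-1}(x)-2U_{p^m-2}(x)\;=\;-2[\odd].$$
Therefore $x^q=-2[\odd]$, a contradiction.
\end{proof}

The next argument is an adaptation of the one in \cite[\S4.3]{CF1}.

\begin{proposition}\label{PropRed}
Every $\Phi$-exact tensor category $\cC$ has a tensor subcategory $\cC^\circ$ of super type and a twisted tensor functor $\cC\to\cC^\circ\boxtimes\cV$.
\end{proposition}
\begin{proof}
For a tensor subcategory $\cU\subset\cV$, let $\cC[\cU]$ consist of the objects $Y$ with $\Phi(Y)\in\cC\boxtimes\cU$. By exactness, it is a tensor subcategory. The category $\cC^\circ=\cC[\sVec]$ is of super type.

Apply \eqref{EqNat} to $F=\Phi_{\cC}$, and then apply $\omega$ to the last factor $\cV$. This shows for $X\in\cC$ that
\begin{equation}\label{EqPrinciple}
\Phi^{\sigma E}_{\cC\boxtimes\cV}(\Phi X)\in\cC\boxtimes\cU\boxtimes\cV\quad\Longrightarrow\quad\Phi X\in\cC[\cU]\boxtimes\cV.
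\end{equation}

Let $Z\in\cC\boxtimes\cV$. The object $Z^{\otimes E}$ has a filtration with associated graded $(Z^{ss})^{\otimes E}$. By Lemma~\ref{LemBasic}(3), the modules annihilated by $\Theta^{\sigma E}$ are closed under extensions. So each simple object of $\cC\boxtimes\cV$ that occurs in $\Phi^{\sigma E}(Z)$ also occurs in $\Phi^{\sigma E}(Z^{ss})$. By Lemma~\ref{LemSimple} for $\sigma E$, it follows that
$$\Phi^{\sigma E}(Z)\in\cC\boxtimes\cV'\boxtimes\cV,$$
where $\cV'\subset\cV$ is the Serre subcategory generated by $\unit$ and $\odd$. By \eqref{EqPrinciple}, $\Phi$ maps $\cC$ to $\cC[\cV']\boxtimes\cV$. By (V2), we have $\cV'=\sVec$, which finishes the proof, unless $p=2$ and $\cV'=\Ver_4^+$.

In the latter case, $\cV'$ is monoidally the category of modules over $\bk[\theta]/\theta^2$ with $\theta$ primitive, see \cite{BE1}. For $Z\in\cC\boxtimes\cV'$, the action of $\theta$ on $Z^{\otimes E}$ is the sum of the $E$-conjugates of $\theta_Z\otimes1\otimes\cdots\otimes1$. Such a trace becomes stably zero under $\omega$, so $\theta$ acts as zero on $\Phi^{\sigma E}(Z)$. By \eqref{EqPrinciple} with $\cU=\Vecc$, the functor $\Phi$ maps $\cC[\cV']$ to $\cC^\circ\boxtimes\cV$. We take the composite
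$$\cC\xrightarrow{\Phi}\cC[\cV']\boxtimes\cV\xrightarrow{\Phi\boxtimes\sigma}\cC^\circ\boxtimes\cV\boxtimes\cV\xrightarrow{\otimes}\cC^\circ\boxtimes\cV.\qedhere$$
\end{proof}

\subsection{Rigidity}\label{SecRigid}
Let $\cC$ be of super type. Then so is $\cC\boxtimes\sVec$, and we assume that $\sVec\subset\cC$. Composing $\Phi$ with the tensor product $\cC\boxtimes\sVec\to\cC$ gives a twisted tensor functor $\Psi:\cC\to\cC$.

\begin{proposition}\label{PropRigid}
Let $X\in\cC$, let $j\ge pq\,\ell(X^{\otimes q})$ and set $Y=\Psi^j(X)$. For every simple $L\in\cC$ and every $v\in\fm$,
$$\beta(\omega_L(Y^{\otimes E}),v)\;\ge\;\ell(\Theta\,\omega_L(Y^{\otimes E})).$$
\end{proposition}
\begin{proof}
Take the chain from Theorem~\ref{ThmDer} for $v$, and set
$$\cC_k=\{Z\in\cC\mid\omega(Z^{\otimes E})\in\cD_k\}.$$
Then $\cC_0=\cC$, and each $\cC_k$ contains $\unit$ and $\odd$. It is closed under direct sums, since the mixed terms in $(Z\oplus Z')^{\otimes E}$ are induced from proper subgroups. It is closed under tensor products by Lemma~\ref{LemOmega}(1).

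By \ref{Extend}, the derivation on $\cD_k$ gives a natural transformation $\delta_Z:\Phi Z\to W\otimes\Phi Z$ on $\cC_k$ which satisfies the Leibniz rule. We have $Z\in\cC_{k+1}$ if and only if $\delta_Z=0$. As $\Phi$ is exact, it follows by induction that each $\cC_k$ is closed under subquotients.

We claim that $\Psi(\cC_k)\subset\cC_{k+1}$. Let $Z\in\cC_k$, and let $N=Z^{\otimes E}$, an object of $\cC_k$ with an action of $E$. By the Leibniz rule, the morphism
$$\delta_N:\;(\Phi Z)^{\otimes E}\to W\otimes(\Phi Z)^{\otimes E}$$
is the sum of the $E$-conjugates of $\delta_Z\otimes1\otimes\cdots\otimes1$. It thus becomes stably zero under $\omega$, and so $\Theta^{\sigma E}(\delta_N)=0$.

Let $Z'\in\cC$ be the coefficient of $\unit$ or of $\odd$ in $\Phi Z=\Theta(N)\in\cC\boxtimes\sVec$. By Theorem~\ref{ThmTheta}, for a suitable $Q\in\cI$,
$$Z'\;=\;\operatorname{coker}\bigl(\Hom_E(Q\otimes V,N)\to\Hom_E(Q,N)\bigr),$$
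where both terms are subobjects of direct sums of copies of $N$. Hence $Z'\in\cC_k$. The functor $\Phi$ is exact and $\sigma$-linear. So $\Phi(Z')$ is given by the same formula with $N$ replaced by $\Phi N$, and with $Q$ and $V$ replaced by their $\sigma$-twists. In other words, it is the corresponding component of $\Theta^{\sigma E}(\Phi N)$. By naturality, $\delta_{Z'}$ is the corresponding component of $\Theta^{\sigma E}(\delta_N)=0$. Thus $Z'\in\cC_{k+1}$, which proves the claim.

It follows that $Y\in\cC_j$. By Lemma~\ref{LemOmega}(2), the indecomposable summands of $\omega(Y^{\otimes E})=\omega\Psi^j(X^{\otimes E})$ have dimension at most $\ell(X^{\otimes q})$. Now apply Theorem~\ref{ThmDer}(2) to each of them.
\end{proof}

\subsection{A dimension function}

\subsubsection{}
For $1\le j\le p$, let $J_j$ be the Jordan block of size $j$, and also its image in $\Ver_p$. Set
$$[j]=\FPdim(J_j)=\sin(j\pi/p)/\sin(\pi/p).$$
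For an operator $z$ on a vector space $M$ with $z^p=0$ and with $m_j$ blocks of size $j$, define
$$\varphi(M,z)\;:=\;\sum_j[j]m_j\;=\;\dim M-\bigl(2-2\cos(\pi/p)\bigr)\sum_{i=1}^{p-1}[i]\rk(z^i).$$
The second expression comes from $m_j=\rk z^{j-1}-2\rk z^j+\rk z^{j+1}$. Clearly $\beta\le\varphi$.

The second expression shows that $\varphi$ is upper semicontinuous in $z$ and subadditive on short exact sequences. If equality holds for a sequence, then the middle term has the same Jordan type as the sum of the outer terms, so the sequence splits, see \cite{Mi}. Since $\alpha_p$ and $C_p$ have the same tensor product rules, we also have
$$\varphi(M\otimes M',z\otimes1+1\otimes z')=\varphi(M,z)\,\varphi(M',z').$$

For a module $M$ over an elementary abelian $p$-group $A$, let $\varphi_A(M)$ be the minimum of $\varphi(M,z)$ over $z$ in the augmentation ideal. It is attained on a dense open subset.

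\begin{lemma}\label{LemDegen}
Let $A=C_p\times A'$ and $M\in\Rep A$. Let $\bigoplus_{j<p}M_j\boxtimes J_j$, with $M_j\in\Rep A'$, be the semisimplification of $M$ with respect to $C_p$. Then $\varphi_A(M)\le\sum_{j<p}[j]\,\varphi_{A'}(M_j)$.
\end{lemma}
\begin{proof}
Let $x=g-1$ for a generator $g$ of $C_p$. Choose $z$ in the augmentation ideal of $\bk A'$ at which all $\varphi_{A'}(M_j)$ are attained. Decompose $M=\bigoplus_{j\le p}M_j\otimes J_j$ over $\bk[x]$, and place $J_j$ in degrees $1-j,3-j,\dots,j-1$, so that $x$ has degree $2$.

As $z$ commutes with $x$, its homogeneous components $z_i$ vanish for $i<0$. Moreover $z_0$ acts on $M_j\otimes J_j$ through the first factor, and for $j<p$ it does so by the action of $z$ on $M_j$. For $\epsilon\in\bk^\times$, conjugation by the grading turns $x+\epsilon^2z$ into $\epsilon^2(x+z_0+\epsilon z_1+\cdots)$. For general $\epsilon$, semicontinuity gives
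$$\varphi(M,x+\epsilon^2z)\;\le\;\varphi(M,x+z_0)\;=\;\sum_{j<p}[j]\,\varphi(M_j,z).\qedhere$$
\end{proof}

\subsubsection{}\label{ad}
The alternating dimension $\ad(X)$ is the supremum of all $N$ for which the antisymmetriser acts non-trivially on $X^{\otimes N}$. By \cite[\S4]{CEO}, it is additive on direct sums, and it is finite in tensor categories of moderate growth. It follows from the definition that it is positive for $X\neq0$ and that $\ad(X^{ss})\le\ad(X)$. Twisted LSM functors do not increase it, and exact ones preserve it.

For an object $X$ of a tensor category $\cC$ of moderate growth, we define
$$\tilde\sd(X)=\sum_{j<p}[j]\,\ad(X\boxtimes J_j)\qquad\text{and}\qquad\sd(X)=\tilde\sd(X^{ss})\le\tilde\sd(X),$$
using $\cC\boxtimes\Ver_p$. The function $\sd$ is additive on short exact sequences and positive on non-zero objects. It takes only finitely many values below any given bound.

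\begin{lemma}\label{LemDim}
Assume that all tensor categories below are of moderate growth.
\begin{enumerate}
\item $\sd(X\boxtimes J_j)=[j]\,\sd(X)$. If $\sVec\subset\cC$, then $\sd(X\otimes\odd)=\sd(X)$.
\item For a twisted LSM functor $G$, we have $\sd(GX)\le\sd(X)$ if $X$ is semisimple or $G$ is exact.
\item $\sd(\Fr X)\le\sd(X)$. If equality holds, then $\Fr(\alpha)\neq0$ for every monomorphism $\alpha:\unit\to X$.
\item For an elementary abelian $p$-group $A\neq1$, we have $\sum_L\sd(L)\,\varphi_A(\omega_L(X^{\otimes A}))\le\sd(\Fr X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $\sum_i[i]J_i$ is an eigenvector for multiplication by $J_j$, with eigenvalue $[j]$. Part (1) follows by applying the tensor functor $\otimes:\Ver_p\boxtimes\Ver_p\to\Ver_p$, and the second claim is the same computation for $J_{p-1}=\odd$.

For semisimple $X$ we have $\sd(GX)\le\tilde\sd(GX)\le\tilde\sd(X)=\sd(X)$. The case of exact $G$ follows by additivity. This proves (2).

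By part (1), for a generator $g$ of $C_p$,
$$\sd(\Fr X)=\sum_L\sd(L)\,\varphi(\omega_L(X^{\otimes p}),g-1).$$
A composition series of $X$ induces a filtration of $X^{\otimes p}$ with associated graded $(X^{ss})^{\otimes p}$. Subadditivity of $\varphi$ gives $\sd(\Fr X)\le\sd(\Fr X^{ss})\le\sd(X)$. Given $\alpha$, we let the composition series start with it. In case of equality, $\varphi$ is additive on the short exact sequence that begins with $\omega_{\unit}(\alpha^{\otimes p})$. So that sequence splits, proving (3).

Denote the left-hand side in (4) by $\Delta_A(X)$, and note that $\Delta_1(X)=\sd(X)$ for the trivial group. Write $A=C_p\times A'$. The semisimplification of $X^{\otimes A}$ with respect to $C_p$ is $\Fr(X^{\otimes A'})\simeq(\Fr X)^{\otimes A'}$. By Lemma~\ref{LemDegen} and part (1),
$$\Delta_A(X)\le\Delta_{A'}(\Fr X),$$
where the right-hand side is computed in $\cC\boxtimes\Ver_p$. Part (4) follows by induction on the rank, using (3).
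\end{proof}

\subsection{Frobenius exactness}

\begin{theorem}\label{ThmFrEx}
Let $\cC$ be of super type. If $\cC$ is of moderate growth, or has a non-zero projective object, then it is Frobenius exact.
\end{theorem}
\begin{proof}
We may assume that $\sVec\subset\cC$, and use $\Psi$ from Section~\ref{SecRigid}.

Assume that $\cC$ is of moderate growth, and let $\alpha:\unit\to X$ be a monomorphism. By Lemma~\ref{LemDim}(2), the sequence $\sd(\Psi^jX)$ is non-increasing, so it is eventually constant. Let $Y=\Psi^jX$ for $j$ large. Proposition~\ref{PropRigid}, the inequality $\beta\le\varphi$ and Lemma~\ref{LemDim} give
\begin{align*}
\sd(Y)=\sd(\Psi Y)&=\sum_L\sd(L)\,\ell(\Theta\,\omega_L(Y^{\otimes E}))\\
&\le\sum_L\sd(L)\,\varphi_E(\omega_L(Y^{\otimes E}))\;\le\;\sd(\Fr Y)\;\le\;\sd(Y).
\end{align*}
So equality holds throughout, and $\Fr(\Psi^j\alpha)\neq0$ by Lemma~\ref{LemDim}(3). By \eqref{EqNat} for $\mF_p$, it follows that $\Fr(\alpha)\neq0$. Hence $\Fr$ is exact.

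Now let $P\neq0$ be projective and let $Y=\Psi^jP$ for $j$ large. Then $\Phi(Y)\neq0$. Apply Proposition~\ref{PropRigid} to $v=g_e-1$ with $e\neq0$. It shows that $\omega(Y^{\otimes E})$ is not projective over the subgroup generated by $e$. This means that $\Fr(Y^{\otimes q/p})\neq0$. So $\Fr(Y)\neq0$, hence $\Fr(P)\neq0$, and $\Fr$ is exact.
\end{proof}

\begin{corollary}\label{CorFib}
A $\Phi^E$-exact tensor category of moderate growth fibres over $\Ver_q$.
\end{corollary}
\begin{proof}
Proposition~\ref{PropRed} and Theorems~\ref{ThmFrEx} and~\ref{ThmCEO} give a twisted tensor functor
$$\cC\to\cC^\circ\boxtimes\cV\to\Ver_p\boxtimes\cV\xrightarrow{\otimes}\cV.$$
We remove the twist using (V3).
\end{proof}

\section{The height}\label{SecHeight}

In this section we determine on which higher Verlinde categories $\Phi^E$ is exact. We set $h=h(E)$.

\subsection{Dickson invariants}
The Dickson invariants $c_1,\dots,c_n$ are the polynomial functions on $E\otimes_{\mF_p}\bk\simeq\fm/\fm^2$ defined by
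$$\prod_{\chi\in\Hom(E,\mF_p)}(t-\chi)\;=\;t^q+c_1t^{q/p}+\cdots+c_nt.$$
They are defined over $\mF_p$, have degrees $q-q/p^j$, and generate the algebra of $GL_n(\mF_p)$-invariants, see \cite{Di}. Recall the point $\mu$ from Lemma~\ref{LemBasic}(1).

\begin{lemma}\label{LemHeight}
We have $c_1(\mu)=\cdots=c_{h-1}(\mu)=0$ and $c_h(\mu)\neq0$.
\end{lemma}
\begin{proof}
For $j\in\mZ$ set $\tau_j=\sum_k\mu_k\lambda_k^{p^j}$, so that $\tau_0=\cdots=\tau_{n-2}=0$ and $\tau_{n-1}=1$. The $\lambda_k$ are roots of $\sum_jb_jt^{p^j}$. The $\mu_k$ are roots of $\sum_jc_j(\mu)t^{p^{n-j}}$, where $c_0=1$. This gives, for all $l\in\mZ$,
$$\sum_{j=0}^nb_j^{p^l}\tau_{l+j}=0\qquad\text{and}\qquad\sum_{j=0}^nc_j(\mu)\,\tau_{l+j}^{p^{n-j}}=0.$$
The first relation for $l=-1$ shows that $\tau_{-1}\neq0$.

Now take $l=-1-i$ with $1\le i\le n$, and assume that $b_j=0=c_j(\mu)$ for $0<j<i$. In both relations only the terms $j=0$ and $j=i$ survive. As $b_0\ne 0$, we find that $b_i=0$ if and only if $\tau_{-1-i}=0$, if and only if $c_i(\mu)=0$. The lemma follows by induction on $i$.
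\end{proof}

\subsection{Evens norms}
For $i\ge1$, set $D_i=2(p^i-1)$ if $p>2$, and $D_i=2^i-1$ if $p=2$. For $p=2$, the sequences below are spliced from the Koszul complexes in \cite{BE2}.

\begin{lemma}\label{LemSeq}
In $\Ver_{p^{i+1}}$ there is an exact sequence
$$0\to\unit\to K_1\to\cdots\to K_{D_i}\to\unit\to0$$
in which each $K_j$ is a direct summand of the tensor product of $T_{p-1}^{[i+1]}$ with some object.
\end{lemma}
\begin{proof}
Let $1\le b<p^i$ and $1\le r<p$. By \cite[II.3.19]{Ja}, $\nabla_{bp-1}\simeq T_{p-1}\otimes\nabla_{b-1}^{(1)}$. The module $\nabla_{bp-1}\otimes\nabla_r$ has a good filtration with factors $\nabla_{bp-1+k}$ for $k=-r,2-r,\dots,r$. By the linkage principle, it has a direct summand $X_{b,r}$ with
$$0\to\nabla_{bp-1-r}\to X_{b,r}\to\nabla_{bp-1+r}\to0.$$
By Lemma~\ref{LemGamma} for $m=i+1$, this sequence stays exact under $\Gamma$. The sequences for $(b,r)$ and $(b+1,p-r)$ can be spliced.

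If $p=2$, splicing for $b=1,\dots,2^i-1$ leads from $\Gamma\nabla_0=\unit$ to $\Gamma\nabla_{2^m-2}=\unit$, as required. If $p>2$, starting with $r=p-1$ leads from $\unit$ to $\Gamma\nabla_{p^m-p}\simeq\odd\otimes\Gamma\nabla_{p-2}$. Starting with $r=1$ leads from $\Gamma\nabla_{p-2}$ to $\odd$. We tensor the second sequence with $\odd$ and splice it to the first.
\end{proof}

\subsubsection{}
Write $D=D_i$. Let $K$ be the complex $\unit\to K_1\to\cdots\to K_D$ in degrees $-D,\dots,0$. It is quasi-isomorphic to $\unit$, and it has a projection $\pi:K\to\unit[D]$. As in the construction of the Evens norm \cite{Ev}, we take the $q$-th tensor power of $\pi$. The complex $K^{\otimes q}$ is $\fS_q$-equivariantly quasi-isomorphic to $\unit$. As $D$ is even or $p=2$, the action on $(\unit[D])^{\otimes q}=\unit[qD]$ is trivial. So $\omega_{\unit}(\pi^{\otimes q})$ defines a class in $H^{qD}(\fS_q,\bk)$. Let $\nu_i\in H^{qD}(E,\bk)$ be its restriction to $E$.

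Modulo nilpotents, $\nu_i$ is a polynomial $\bar\nu_i$ of degree $q(p^i-1)$ on $E\otimes\bk$. It is invariant under the normaliser of $E$ in $\fS_q$, so it is a polynomial in $c_1,\dots,c_n$. Set $\mu'=\mu$ if $p=2$, and $\mu'=(\mu_1^p,\dots,\mu_n^p)$ if $p>2$. By the comparison of rank varieties with cohomological varieties, see \cite[Chapter~1]{Be}, the restriction of $\nu_i$ to $\bk[u]$ is non-zero if and only if $\bar\nu_i(\mu')\neq0$. In that case the restriction is a stable isomorphism.

\begin{lemma}\label{LemNorm}
\begin{enumerate}
\item If $\bar\nu_i(\mu')=0$, then $\Phi(T_{p-1}^{[i+1]})\neq0$.
\item If $\bar\nu_i(\mu')\neq0$, then $\Ver_{p^{i+1}}$ is not $\Phi$-exact.
\item Modulo $(c_1,\dots,c_{h-1})$, the polynomial $\bar\nu_i$ is zero for $i<h$, and $\bar\nu_h$ is a scalar multiple of $c_h^{p^h}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $\Phi(T_{p-1}^{[i+1]})=0$, so that $\Phi(K_j)=0$ for all $j$. Each term of the kernel of $\pi^{\otimes E}$ is a direct sum of objects $K_j^{\otimes E}$ and of objects induced from proper subgroups. By Lemma~\ref{LemBasic}(3), $\omega_{\unit}$ sends these to free $\bk[u]$-modules. So $\nu_i$ restricts to a stable isomorphism over $\bk[u]$. This proves (1).

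Let $P\neq0$ be projective in $\Ver_{p^{i+1}}$. There is a quasi-isomorphism $P\to K\otimes P$, and its composite with $\pi\otimes P$ is zero for degree reasons. Taking tensor powers shows that $\pi^{\otimes E}\otimes P^{\otimes E}$ is zero in the $E$-equivariant derived category. By Lemma~\ref{LemOmega}(1), we get $\nu_i\otimes M=0$ for $M=\omega(P^{\otimes E})$. If $\bar\nu_i(\mu')\neq0$, then the cone of $\nu_i$ is free over $\bk[u]$, so $S\otimes\nu_i$ is a stable isomorphism. Hence $S\otimes M$ is projective and $\Phi(P)=0$. This proves (2).

Finally, let $\prod_{j\ge h}c_j^{a_j}$ be a monomial of degree $q(p^i-1)$, so that $\sum_ja_j(1-p^{-j})=p^i-1$. Then $k=\sum_ja_jp^{-j}$ is a positive integer, and
$$p^i-1\;=\;\sum_{j\ge h}a_jp^{-j}(p^j-1)\;\ge\;k(p^h-1).$$
This forces $i\ge h$. For $i=h$ it forces $k=1$ and $a_j=0$ for $j>h$, which proves (3).
\end{proof}

\begin{proposition}\label{PropVer}
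The category $\Ver_{p^m}$ is $\Phi^E$-exact if and only if $m\le h(E)$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{LemHeight} and~\ref{LemNorm}, we have $\Phi(T^{[j]}_{p-1})\neq0$ for $2\le j\le h$. The tensor product of these objects $T^{[j]}_{p-1}$ is projective in $\Ver_{p^h}$ by (V1), and $\Phi$ does not annihilate it. So $\Ver_{p^h}$ is $\Phi$-exact.

It remains to show that $\Ver_{p^{h+1}}$ is not. By the same two lemmas, it suffices to show that $\bar\nu_h\notin(c_1,\dots,c_{h-1})$. Assume otherwise, and restrict to a subgroup $E'<E$ of order $p^h$. Over $E'$, the complex $K^{\otimes E}$ is the $[E:E']$-th tensor power of $K^{\otimes E'}$. So $\nu_h$ restricts to a power of the analogous class $\nu_h'$ of $E'$. Likewise $c_j$, for $j\le h$, restricts to a power of the Dickson invariant $c'_j$ of $E'$. Hence $\bar\nu_h'$ vanishes wherever $c_1',\dots,c_{h-1}'$ do.

These classes depend only on the abstract group $E'$, which we now identify with $\mF_{p^h}$. This subgroup of $\bk$ has height $h$. By Lemma~\ref{LemNorm}(1) and the first paragraph, $\Phi^{\mF_{p^h}}$ annihilates none of the $T_{p-1}^{[j]}$ with $2\le j\le h+1$. So it is exact on $\Ver_{p^{h+1}}$. By Corollary~\ref{CorFib}, $\Ver_{p^{h+1}}$ then fibres over $\Ver_{p^h}$, which contradicts incompressibility.
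\end{proof}

\subsection{Proofs of Theorems~\ref{ThmA} and~\ref{ThmC}}\label{SecProofs}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
A category that fibres over $\Ver_{p^h}$ is $\Phi$-exact by Proposition~\ref{PropVer}.

Conversely, let $\cC$ be $\Phi$-exact and of moderate growth. By Corollary~\ref{CorFib}, there is a surjective tensor functor $F:\cC\to\cU$ to a tensor subcategory $\cU\subset\Ver_q$. A projective object $P\neq0$ of $\cU$ is also injective. Being a subquotient of some $F(X)$, it is therefore a direct summand, say $F(X)=P\oplus Y$. The functor $\Phi\circ F$ is exact by \eqref{EqNat}. So \ref{ad} gives
$$\ad(P)+\ad(Y)\;=\;\ad(X)\;=\;\ad(\Phi P)+\ad(\Phi Y)\;\le\;\ad(\Phi P)+\ad(Y).$$
All terms are finite, so $\Phi(P)\neq0$, and $\cU$ is $\Phi$-exact.

If $\cU$ were not contained in $\Ver_{p^h}$, then by (V2) it would contain a non-zero projective object of $\Ver_{p^{h+1}}$. But $\Phi$ annihilates such objects by Proposition~\ref{PropVer}. Hence $\cC$ fibres over $\Ver_{p^h}$. The last sentence of the theorem follows by considering $\cC=\Ver_{p^n}$.
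\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Let $\cC$ be $\Phi$-exact, and take $\cC^\circ$ from Proposition~\ref{PropRed}. The largest quotient in $\cC^\circ$ of the projective cover of $\unit$ is a non-zero projective object of $\cC^\circ$. So $\cC^\circ$ is Frobenius exact by Theorem~\ref{ThmFrEx}. We obtain $\cS$ by twisting the linear structure of $\cC^\circ$, and use (V3) to make the functor to $\cS\boxtimes\Ver_q$ linear.

Conversely, let $\cS$ be Frobenius exact and let $\alpha:\unit\to X$ be a monomorphism in $\cS$. Then $\alpha^{\otimes p}$ induces a monomorphism from $\unit$ to the $C_p$-coinvariants of $X^{\otimes p}$. By iteration, $\alpha^{\otimes q}$ is non-zero in the coinvariants of the iterated wreath product $C_p\wr\cdots\wr C_p$, and hence in those of its subgroup $E$. So $\omega_{\unit}(\alpha^{\otimes E})$ is split and $\Phi(\alpha)\neq0$. Thus $\cS$ is $\Phi$-exact, as is $\Ver_q$ by Proposition~\ref{PropVer}. The Deligne product of two $\Phi$-exact categories is $\Phi$-exact, see \cite[\S4.1]{CF1}.
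\end{proof}

\section{Symmetric groups}\label{SecSym}

Let $\cC$ be a tensor category of moderate growth, and let $I$ be the injective hull of $\unit$ in $\operatorname{Ind}\cC$. We extend $\omega$ to ind-objects by continuity, and Lemma~\ref{LemOmega} remains valid. We need two results on modules of possibly infinite dimension.
\begin{itemize}
\item A module over a finite group is projective if its restrictions to all elementary abelian $p$-subgroups are projective, see \cite{Ch}.
\item A module over an elementary abelian $p$-group is projective if, after each extension of scalars to an algebraically closed field $\mK$, it is free over $\mK[z]$ for all $z\in\fm_{\mK}\setminus\fm_{\mK}^2$. Freeness over $\mK[z]$ depends only on the line spanned by $z$ in $\fm_{\mK}/\fm_{\mK}^2$. See \cite{BCR,FP}.
\end{itemize}

\subsection{Tensor powers of the injective hull}

\begin{proposition}\label{PropProj}
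If $\cC$ does not fibre over $\Ver_q$, then $R_m=\omega(I^{\otimes C_p^m})$ is a projective $C_p^m$-module for all $m\le n$, and $\omega(I^{\otimes q})$ is a projective $\fS_q$-module.
\end{proposition}
\begin{proof}
Let $\mK\supset\bk$ be algebraically closed. The scalar extension $\cC_{\mK}$ is a tensor category of moderate growth, see \cite[\S2]{EO}. The formation of $\omega$, of $I$ and of $\Phi^{\mF_q}$ commutes with this extension. By Theorem~\ref{ThmA}, $\cC$ is not $\Phi^{\mF_q}$-exact, so neither is $\cC_{\mK}$. Hence $\cC_{\mK}$ does not fibre over $\Ver_q$.

We treat $R_m$ by induction on $m$, the case $m=0$ being trivial. By Lemma~\ref{LemOmega}(1), the restriction of $R_m$ to a subgroup of index $p$ is a direct sum of summands of $R_{m-1}^{\otimes p}$, so it is projective. It therefore suffices to show that $R=\mK\otimes R_m$ is free at each point $\mu\in\mK^m$ whose coordinates are linearly independent over $\mF_p$.

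Choose $\lambda\neq0$ in $\mK^m$ with $\sum_i\mu_i\lambda_i^{p^j}=0$ for $0\le j\le m-2$. After extracting $p^j$-th roots, these are $m-1$ linear equations, so a solution exists. By Moore's determinant, the $\lambda_i$ are linearly independent over $\mF_p$, and the equations determine $\mu$ up to a scalar; see also \cite[\S2.1]{CF2}. So the $\lambda_i$ identify $C_p^m$ with a subgroup $E\subset\mK$ whose element $u$ from Lemma~\ref{LemBasic}(1) lies over the line through $\mu$.

By Corollary~\ref{CorFib}, $\Phi^E$ annihilates some monomorphism $\alpha:\unit\to X$ in $\cC_{\mK}$. Set $f=\omega_{\unit}(\alpha^{\otimes E})$. Since $\Theta^E(f)=0$, the morphism $S\otimes f^{\otimes N}$ is stably zero for large $N$, by Lemma~\ref{LemBasic}(2).

On the other hand, $I\otimes\alpha$ is a split monomorphism because $I$ is injective. So $I^{\otimes E}\otimes\alpha^{\otimes E}$ splits equivariantly. By Lemma~\ref{LemOmega}(1), $R\otimes f$ is a split monomorphism, and hence so is $R\otimes f^{\otimes N}$. It follows that $S\otimes R$ is projective. Thus the Tate cohomology of $R$ over $\mK[u]$ vanishes, and $R$ is free over $\mK[u]$. This completes the induction.

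Finally, let $A<\fS_q$ be an elementary abelian $p$-subgroup, with orbits $A/A_k$. These have order at most $q$, and $\bigcap_kA_k=1$. We have $I^{\otimes q}=\bigotimes_kI^{\otimes A/A_k}$ over $A$. By Lemma~\ref{LemOmega}(1) and the first part, $\omega(I^{\otimes q})$ is a summand of a direct sum of copies of the free $A$-module $\bigotimes_k\bk[A/A_k]$. So it is projective over every such $A$, and hence over $\fS_q$.
\end{proof}

\subsection{The criterion}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
We show that (1) implies (2). Let $E=\mF_q$, viewed as a regular subgroup of $\fS_q$. If $\alpha^{\otimes q}$ factors through the image of the symmetriser, then it factors through the image of $\sum_{e\in E}g_e$. Then $\omega_{\unit}(\alpha^{\otimes E})$ is stably zero, so $\Phi^E(\alpha)=0$. By Theorem~\ref{ThmA}, $\cC$ does not fibre over $\Ver_q$.

The module $\Hom(I^{\otimes q},I)$ is the dual of $M=\omega_{\unit}(I^{\otimes q})$, so it is projective if and only if $M$ is. Hence (3) implies (1) by Proposition~\ref{PropProj}.

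To show that (2) implies (3), assume that $M$ is projective. Then the invariant line $\omega_{\unit}(\unit)\subset M$ lies in the image of the symmetriser. This already happens in $\omega_{\unit}(X^{\otimes q})$ for some subobject $\unit\subset X\subset I$ of finite length. So $\omega_{\unit}$ annihilates the morphism from $\unit$ to the cokernel of the symmetriser on $X^{\otimes q}$. That morphism is therefore zero, and (2) fails.
\end{proof}

\begin{remark}
It is asked in \cite[\S7.1]{CF1}, for $p=2$ and $E=C_2^2$, whether the $\Phi_\infty$-type of every tensor category is $\Vecc$. In our notation, the question is whether $\omega(X^{\otimes E})$ never has a summand $\Sigma^a$ with $a\neq0$. The answer is negative. Take $\cC=\Ver_8$ and $X=I/\unit$. By Proposition~\ref{PropProj} for $q=4$, the functor $\omega_{\unit}$ sends all terms of the complex $(\unit\to I)^{\otimes E}$ other than the first to projective modules. So $\omega_{\unit}(X^{\otimes E})$ is stably isomorphic to $\Sigma^4$.
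\end{remark}

\end{document}
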